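\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\bB{\mathbb{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cH{\mathcal{H}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cL{\mathcal{L}}
\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}
\newcommand\cR{\mathcal{R}}
\newcommand\cT{\mathcal{T}}
\newcommand\bH{\mathbf{H}}
\newcommand\bS{\mathbf{S}}
\newcommand\bV{\mathbf{V}}
\newcommand\fd{\mathfrak{d}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fp{\mathfrak{p}}
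\newcommand\g{\mathfrak{g}}
\newcommand\ten{\otimes}
\newcommand\eps{\varepsilon}
\renewcommand\H{\mathrm{H}}
\newcommand\RG{\mathrm{R}\Gamma}
\newcommand\Hom{\mathrm{Hom}}
\newcommand\End{\mathrm{End}}
\newcommand\Gal{\mathrm{Gal}}
\newcommand\GL{\mathrm{GL}}
\newcommand\Fil{\mathrm{Fil}}
\newcommand\Gr{\mathrm{Gr}}
\newcommand\Sym{\mathrm{Sym}}
\newcommand\Lie{\mathrm{Lie}\,}
\newcommand\ad{\mathrm{ad}\,}
\newcommand\ab{\mathrm{ab}}
\newcommand\met{\mathrm{met}}
\newcommand\aff{\mathrm{aff}}
\newcommand\dR{\mathrm{dR}}
\newcommand\st{\mathrm{st}}
\newcommand\cris{\mathrm{cris}}

\begin{document}
\title{Galois actions on the pro-$p$-unipotent fundamental group\\ determine $p$-adic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

In \cite{Pri04}, Pridham studied the Galois action on the pro-$l$-unipotent fundamental group of a variety with potentially good reduction over a finite extension $K$ of $\Q_p$. When the variety is smooth and projective and $l\ne p$, the action can be read off from $\H^1$, $\H^2$ and the cup product (ibid.\ Theorem 1.14). For $l=p$, he obtained the same description after tensoring with $B_{\cris}^{\phi}$ (ibid.\ Theorem 1.17). Our aim is to show that, before tensoring, the action at $l=p$ is rich enough to determine a curve and all dominant maps to it.

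Write $G=\Gal(\bar K/K)$, and let $\cL(X)$ be the $\Q_p$-Lie algebra of the pro-unipotent fundamental group of $X_{\bar K}$. For any smooth projective variety $X$ and any smooth projective curve $Y$ of genus at least two, with no condition on their reduction, we prove (Theorem \ref{main}) that
$$
\{\text{dominant $K$-morphisms } X\to Y\}\ \cong\ \frac{\{\text{$G$-equivariant surjections } \cL(X)\to\cL(Y)\}}{\text{inner automorphisms}}.
$$
The same holds for the metabelian quotients of the Lie algebras. In particular, a curve with good reduction is determined by Frobenius and the Hodge filtration on its unipotent de Rham fundamental group, and the factor $B_{\cris}^{\phi}$ above cannot be removed for any curve of genus at least two.

This is Grothendieck's anabelian conjecture for projective curves, with the fundamental group replaced by a Lie algebra. Mochizuki \cite{Moc99} proved the conjecture over $K$ for the pro-$p$ fundamental group, and reconstructed curves from its five-step solvable quotient. Over finitely generated fields of characteristic zero, Yamaguchi \cite{Yam26} has recently reconstructed curves from the profinite metabelian quotient. Both arguments compare finite covers of $X$ and $Y$, and an isomorphism of Lie algebras does not identify any such covers. The complex Torelli theorem of Hain and Pulte \cite{Hai87,Pul88} likewise uses an integral lattice. Over $K$, it was known that $\cL(Y)$ detects good reduction \cite{AIK15}. Our proof uses none of the earlier anabelian theorems.

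Section \ref{one} shows that a surjection of Lie algebras gives a non-zero map between Alexander modules over an Iwasawa algebra, commuting with a normal subgroup $G_\infty$ of $G$. Such a map can be specialised at almost all torsion characters. Section \ref{bundles} contains the algebraic geometry which will turn it into a morphism of curves.

The main step is in Section \ref{phodge}. We show that, as the order of a $p$-power torsion character grows, the nearby periods converge to an algebraic map: evaluation of sections of a line bundle at the zeros of a differential. In Section \ref{cons} we deduce that $G_\infty$ acts irreducibly on the Alexander module, and then prove the theorem.

\section{The pro-$p$-unipotent fundamental group}\label{one}

Let $C$ be the completion of $\bar K$. A \emph{variety} will be smooth, projective and geometrically connected, and a \emph{curve} will be a variety of dimension one and genus at least two.

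For a variety $X$, let $\cL(X)$ be the $\Q_p$-Malcev Lie algebra of $\pi_1(X_{\bar K})$, and $\cL^{\met}(X)$ its maximal metabelian quotient. Write $\Gamma_k$ for the lower central series of either. Their abelianisation $V_X$ is the rational Tate module of the Albanese variety. The group $G$ acts on them up to inner automorphisms $\exp(\ad u)$, and a rational base point lifts this to a genuine action.

\begin{definition}
A continuous homomorphism $\alpha$ between such Lie algebras is \emph{equivariant} if, for each $\sigma\in G$, the maps $\alpha\sigma$ and $\sigma\alpha$ differ by an inner automorphism of the target.
\end{definition}

We use some standard facts about a curve $Y$. Its Lie algebra is the completion of the free Lie algebra on $V_Y$ modulo the symplectic class. No non-zero translation preserves $Y$ inside its Jacobian $J_Y$, so a dominant morphism $f:X\to Y$ is determined by $f_*:V_X\to V_Y$. Such morphisms are rigid. They therefore form a countable set, which is unchanged by extending an algebraically closed ground field.

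\subsection{Weights}

For a semistable representation $M$, put $D(M)=D_{\dR}(M)\ten_KC$. Having fixed a branch of the logarithm, we identify this with $D_{\st}(M)\ten C$. It then carries the Hodge filtration $\Fil$, the monodromy operator $N$, and the linear power $\Phi$ of Frobenius. The \emph{weights} and \emph{slopes} of $D(M)$ are those of the eigenvalues of $\Phi$, and its \emph{Hodge weights} are the jumps of $\Fil$. Thus $\H^1$ of a curve has Hodge weights $0$ and $1$. Each functor $\Fil^iD$ is exact, and the sum of the Hodge weights equals the sum of the slopes. We apply $D$ to inverse systems termwise.

\begin{definition}
A $(\Phi,N)$-module is \emph{pure of weight $w$} if the eigenvalues of $\Phi$ are Weil numbers, and $N^i$ maps the part of weight $w+i$ isomorphically to the part of weight $w-i$ for all $i\ge0$.
\end{definition}

Purity is preserved by duals, tensor products, direct summands, and cokernels of maps between pure modules of equal weight. In a pure module of weight $w$, the kernel of $N$ has weights $\le w$. By \cite{CI99}, the Tate module of a semistable abelian variety is pure of weight $-1$. Its parts of weights $0$ and $-2$ have slopes $0$ and $-1$.

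\begin{lemma}\label{unique}
Let $X$ be a variety and $Y$ a curve. Two equivariant surjections $\alpha,\beta:\cL(X)\to\cL(Y)$ with $\alpha^{\ab}=\beta^{\ab}$ differ by an inner automorphism. The same is true for $\cL^{\met}$.
\begin{proof}
Enlarge $K$ so that there are rational base points and $V_X,V_Y$ are semistable. The target is isomorphic to the completion of its associated graded algebra. The piece $\Gr^k=\Gamma_k/\Gamma_{k+1}$ is a direct summand of $V_Y^{\ten k}$, so is pure of weight $-k$.

Suppose that $\alpha\equiv\beta$ modulo $\Gamma_k$, with $k\ge2$. Modulo $\Gamma_{k+1}$, the difference $\beta-\alpha$ is a linear map $d:V_X\to\Gr^k$. Write $\sigma\alpha\sigma^{-1}=i\alpha$ and $\sigma\beta\sigma^{-1}=i'\beta$, with $i,i'$ inner. Since $\alpha$ is onto, $i^{-1}i'$ is trivial modulo $\Gamma_k$. Using the grading, we see that it is $\exp(\ad z)$ for some $z\in\Gamma_{k-1}$. Hence $\sigma(d)-d=(\ad z)\circ\alpha^{\ab}$, so $d$ is $G$-invariant in the cokernel of
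$$
\Gr^{k-1}\to\Hom(V_X,\Gr^k).
$$
This cokernel is pure of weight $1-k<0$, so has no invariants. Conjugating $\beta$ by an element of $\Gamma_{k-1}$ therefore makes it agree with $\alpha$ modulo $\Gamma_{k+1}$. The product of these corrections converges.
\end{proof}
\end{lemma}

\subsection{Alexander modules}\label{alex}

Fix curves $X,Y$ and an equivariant surjection $\alpha:\cL^{\met}(X)\to\cL^{\met}(Y)$, and put $V=V_Y$. Enlarge $K$ so that both curves have rational base points and their Jacobians have split semistable reduction.

Write $\alpha\sigma=\exp(\ad u_\sigma)\sigma\alpha$, and let $c_\sigma\in V$ be the image of $u_\sigma$. The map $\ad:V\to\Hom(V,\Gr^2)$ is injective, so $c$ is a well-defined continuous cocycle. Let $B_e=B_{\cris}^{\phi}$, and recall that $\H^1_e$ and $\H^1_g$ are the kernels of the maps from $\H^1(K,V)$ to the cohomology of $V\ten B_e$ and of $V\ten B_{\dR}$.

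\begin{lemma}\label{he}
The class of $c$ lies in $\H^1_e(K,V)$.
\begin{proof}
The representations $\cL(X)/\Gamma_3$ and $\cL(Y)/\Gamma_3$ are de Rham (\cite{AIK15}, \cite{DN18}). The twist of the second by $c$ is a quotient of the first, so is also de Rham. The twisted and untwisted actions give two extensions of $V$ by $\Gr^2$, whose classes differ by $\pm\ad c$. Thus $\ad c\in\H^1_g$. As $\ad$ is a split injection of $\mathrm{GSp}(V)$-modules, $c\in\H^1_g(K,V)$. By \cite{BK90} Example 3.11, the groups $\H^1_g$ and $\H^1_e$ both equal the image of $J_Y(K)\ten\Q$.
\end{proof}
\end{lemma}

Using the base points to split $\pi_1(X)$ and $\pi_1(Y)$, define homomorphisms to $V\rtimes G$ by
$$
\rho_Y(\gamma,\sigma)=(\gamma^{\ab},\sigma),\qquad \rho_X(\gamma,\sigma)=(\alpha^{\ab}(\gamma^{\ab})+c_\sigma,\sigma).
$$
Choose a $G$-stable lattice $T\subset V$ such that both land in $T\rtimes G$. For $Z\in\{X,Y\}$, the map $\rho_Z$ defines a $V$-torsor $\cT$ on $Z$. It is the pushout of the Abel--Jacobi torsor along a surjection $V_Z\to V$, twisted by a constant class. By Lemma \ref{he}, its fibre at every closed point has class in $\H^1_e$.

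\begin{definition}
Let $\Lambda=\Z_p[[T]][1/p]$, with its action of $T\rtimes G$. The \emph{Alexander module} of $Z$ is $\cH_Z=\H^1(\pi_1(Z_{\bar K}),\Lambda)$. The group $G$ acts on it semilinearly, and $G_\infty=\ker(G\to\GL(V))$ acts linearly.
\end{definition}

The Galois action on such modules was first studied by Ihara \cite{Iha86}. If $Z$ has genus $g$, then $\cH_Z$ is computed by a complex $\Lambda\to\Lambda^{2g}\to\Lambda$. It is therefore finitely generated of rank $2g-2$, and its completion at a maximal ideal $\fm$ is $\varprojlim\H^1(Z_{\bar K},\Lambda/\fm^k)$. If the character of $\pi_1(Z_{\bar K})$ defined by $\fm$ is non-trivial, the completion is free, with truncations $\H^1(Z_{\bar K},\Lambda/\fm^k)$.

The completion of $\Lambda$ at the augmentation ideal is the completed symmetric algebra $S$ of $V$. Write $S_k$ for its quotient by the terms of degree $\ge k$.

\begin{lemma}\label{spread}
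The $\Lambda$-module $\Hom_\Lambda(\cH_Y,\cH_X)^{G_\infty}$ has positive rank.
\begin{proof}
A cocycle with values in $S_k$ is a lift of the map $\pi_1(Z_{\bar K})\to V$ to the metabelian unipotent group $S_k\rtimes V$. Hence $\H^1(Z_{\bar K},S_k)=\H^1(\cL^{\met}(Z),S_k)$, and $\alpha$ induces an injection
$$
\cH_Y\ten_\Lambda S\to\cH_X\ten_\Lambda S.
$$
Inner automorphisms act trivially on cohomology, so the definition of $\rho_X$ makes this $G$-equivariant.

Since $\Lambda$ is Noetherian, the $G_\infty$-invariants of a finitely generated module are the common kernel of finitely many operators $\sigma-1$. They therefore commute with the flat extension $\Lambda\to S$. The injection above is thus a non-torsion element of $\Hom_\Lambda(\cH_Y,\cH_X)^{G_\infty}\ten_\Lambda S$.
\end{proof}
\end{lemma}

Fix compatible primitive $p^n$th roots of unity $\zeta_n$, and let $E_n=\Q_p(\zeta_n)$, regarded as a coefficient field. A surjection $\xi:T\to\Z_p$ gives characters $\chi_n=\zeta_n^{\xi}$, and maximal ideals $\fm_n$ of $\Lambda$ with residue fields $E_n$. The map $\gamma\mapsto\chi_n(\gamma)\exp(\gamma)$ identifies the completion of $\Lambda$ at $\fm_n$ with $E_n\ten S$.

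When working at $\fm_n$, we tacitly replace $K$ by a large finite extension depending on $n$, so that in particular $\chi_n$ is Galois invariant. A hat will denote completion at $\fm_n$, and $M_Z=\H^1(Z_{\bar K},E_n(\chi_n))$. For large $n$, this is the fibre of $\hat\cH_Z$. It is a direct summand of $\H^1$ of a cyclic cover of $Z$, so is pure of weight $1$. For an $E_n$-linear representation $M$, we have $D(M)=\bigoplus_\tau D_\tau(M)$, where $\tau$ runs over the embeddings $E_n\to C$.

\section{Line bundles and zeros of differentials}\label{bundles}

In this section the ground field is any algebraically closed field of characteristic zero. Let $Z$ be a curve of genus $g$, with Jacobian $J$, canonical bundle $\omega$, and Poincar\'e bundle $\cP$ normalised at a base point. Fix a non-zero $\theta\in\H^0(Z,\omega)$ with divisor $\fd$, and put $\bH=\H^0(\fd,\omega|_\fd)$. This has dimension $2g-2$.

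\begin{definition}
Let $\cJ$ be the commutative algebraic group of triples $b=(L_b,\nabla_b,(e_x))$, where $L_b\in J$, $\nabla_b$ is a connection on $L_b$, and $e_x$ is a basis of its fibre at each zero $x$ of $\theta$. Extending the $e_x$ horizontally trivialises $L_b|_\fd$. For $b$ in the open set $\cJ^\circ$ where $L_b$ is non-trivial, define
$$
P(b)=\mathrm{Im}\big(\H^0(Z,L_b\ten\omega)\to\bH\big).
$$
This has dimension $g-1$.
\end{definition}

The kernel of $\cJ\to J$ is affine. It acts linearly on $\bH$ by changing the trivialisation, and $P$ is equivariant for this action. Given a connected algebraic subgroup $A$ of $\cJ$, or of a product of two such groups, let $A^{\aff}$ be the identity component of the kernel of its projection to the Jacobians. The quotient $\bar A=A/A^{\aff}$ is an abelian variety.

\subsection{Stability}

Call $\theta$ \emph{general} if its zeros are simple, and no difference $[x-x']$ of distinct zeros lies in a proper algebraic subgroup of $J$.

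The remaining forms lie in a countable union of proper closed subsets. Indeed, $J$ has countably many algebraic subgroups. The pairs $(x,x')$ whose difference lies in a given proper subgroup form a set of dimension at most one, containing only finitely many hyperelliptic conjugate pairs. A conjugate pair imposes one condition on $\theta$, and any other pair of distinct points imposes two.

\begin{lemma}\label{stable}
Let $\theta$ be general, $A\subset\cJ$ a connected subgroup, and $b\in\cJ^\circ$.
\begin{enumerate}
\item If $A$ has non-zero image in $J$, the spaces $P(b')$, for $b'\in bA\cap\cJ^\circ$, span $\bH$.
\item If $A$ surjects onto $J$, then for every subspace $0\ne U\subsetneq\bH$ we have
$$
\dim(U\cap P(b'))<\tfrac12\dim U
$$
for all $b'$ in a dense open subset of $bA$.
\end{enumerate}
\begin{proof}
The space $\bH$ is a sum of lines $\bH_x$, on which $A^{\aff}$ acts by characters. If the characters for $x$ and $x'$ agree, then $\cP_x\ten\cP_{x'}^{-1}$ is trivial on $\bar A$. Then $[x-x']$ lies in the kernel of $J\to\bar A^\vee$, a proper subgroup, so $x=x'$. Every $A^{\aff}$-stable subspace is thus a sum of lines $\bH_x$.

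The span in (1) is $A^{\aff}$-stable. If it omits $\bH_x$, then $x$ is a base point of each $L_{b'}\ten\omega$, so $L_{b'}^{-1}(x)$ is effective. A translate of a non-zero abelian subvariety then lies in $x-Z$, which is impossible as $g\ge2$.

For (2), consider the subspaces $U$ of dimension $r$ with $\dim(U\cap P(b'))\ge r/2$ for all $b'$. They form a closed $A^{\aff}$-stable subset of the Grassmannian. If it is non-empty, Borel's fixed point theorem gives a member $\bigoplus_{x\in I}\bH_x$. Its intersection with $P(b')$ is $\H^0(L_{b'}(I))$. For generic $L_{b'}$ this has dimension $\max(0,r-g+1)$, which is less than $r/2$ when $0<r<2g-2$. Semicontinuity finishes the proof.
\end{proof}
\end{lemma}

\subsection{Recovering morphisms}

We now use Mukai's equivalence \cite{Muk81}: the integral transform with kernel the Poincar\'e bundle identifies the derived categories of dual abelian varieties. Take two curves $X,Y$ with arbitrary non-zero forms $\theta_X,\theta_Y$.

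\begin{theorem}\label{fourier}
Let $A\subset\cJ_X\times\cJ_Y$ be a connected subgroup which surjects onto $J_Y$, and whose image in $J_X$ has dimension at least two. Let $b\in\cJ_X^\circ\times\cJ_Y^\circ$ have underlying bundles $L_X,L_Y$. Suppose that a non-zero linear map $a:\bH_Y\to\bH_X$ satisfies
$$
aP(b'_Y)\subset P(b'_X)\qquad\text{for all } b'\in bA\cap(\cJ_X^\circ\times\cJ_Y^\circ).
$$
Then there is a dominant morphism $f:X\to Y$ with $f^*L_Y\cong L_X$.
\begin{proof}
For $Z\in\{X,Y\}$, the dual of $\bar A\to J_Z$ gives a finite map $\pi_Z:Z\to\bar A^\vee$. Apply the transform to the image under $\pi_{Z*}$ of
$$
0\to L_Z\xrightarrow{\theta_Z}L_Z\ten\omega\to(L_Z\ten\omega)|_\fd\to0.
$$
This gives an exact sequence
$$
0\to\cF_Z\to\cC_Z\to\cG_Z
$$
on $\bar A$. Here $\cG_Z[-1]$ is the transform of $\pi_{Z*}L_Z$, the vector bundle $\cC_Z$ is the transform of the third term, and $\cF_Z$ is the zeroth cohomology of the transform of the middle term. The last map is onto away from the locus $W_Z$ where $L_Z\ten\cP$ is trivial on the fibre.

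If non-empty, $W_Z$ is smooth of codimension $c_Z\ge2$, the dimension of the image of $\bar A$ in $J_Z$. Away from $W_Z$, the sheaf $\cG_Z$ is locally free. Near $W_Z$ it is the cokernel of
$$
(s_1,\dots,s_{c_Z},0,\dots,0):\cO\to\cO^{g_Z},
$$
where the $s_i$ are equations for $W_Z$. So $\cG_Z$ is reflexive if $c_Z\ge3$, and is locally $I_{W_Z}\oplus\cO^{g_Z-2}$ if $c_Z=2$.

The maps $a$ satisfying the hypothesis form, with zero, an $A^{\aff}$-stable vector space. We may therefore take $a$ to be an eigenvector. On $A$, the bundle $\cC_Z$ is trivialised with fibre $\bH_Z$, so $a$ descends to a map $\cC_Y\ten Q\to\cC_X$ on $\bar A$. The line bundle $Q$ comes from a commutative extension of $\bar A$ by $\mathbb{G}_m$, so lies in $\mathrm{Pic}^0$. We absorb it by translating $\pi_Y$.

Away from $W_X\cup W_Y$, the map $a$ induces $\cG_Y\to\cG_X$. This extends to $u:\cG_Y\to\cG_X^{\vee\vee}$, taking the image of $\cC_Y$ into $\cG_X$. We claim that $u$ lands in $\cG_X$. The sheaf $\cG_X^{\vee\vee}/\cG_X$ is zero unless $c_X=2$, when it is a line bundle on $W_X$. So a failure of the claim would be visible at a generic point $w$ of $W_X$, of codimension two and lying in $W_Y$. Then $g_Y=c_Y=2$, and $\cG_{Y,w}$ is the maximal ideal $\fm_w$. Any map from $\fm_w$ to a free module extends to $\cO_w$, so
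$$
u(\cG_{Y,w})\subset\fm_w\,\cG_{X,w}^{\vee\vee}\subset\cG_{X,w}.
$$
This proves the claim.

Moreover $u\ne0$. Otherwise $a$ would give a non-zero map $\cC_Y\to\cF_X$. By Mukai's equivalence, this would come from a non-zero map from a sheaf of finite length to $\pi_{X*}(L_X\ten\omega)$, and there are none.

Applying the equivalence to $u$ gives a non-zero map $\pi_{Y*}L_Y\to\pi_{X*}L_X$. In particular $\pi_X(X)=\pi_Y(Y)$. The map $J_Y\to\bar A^\vee$ has finite kernel, and no non-zero translation preserves $Y$, so $\pi_Y$ is birational onto its image. Thus $\pi_X=\pi_Y f$ for a dominant $f:X\to Y$. Our map $L_Y\to f_*L_X$ is generically $\cO_Y$-linear, hence $\cO_Y$-linear. Its adjoint $f^*L_Y\to L_X$ is a non-zero map between line bundles of degree zero, so is an isomorphism.
\end{proof}
\end{theorem}

\section{$p$-adic Hodge theory}\label{phodge}

We return to the setting of Section \ref{alex}. Fix $Z\in\{X,Y\}$ and a surjection $\xi:T\to\Z_p$. Using the $\zeta_n$, view $\xi\circ\rho_Z$ as a class in $\H^1(Z_C,\Z_p(1))$, and let $\theta\in\H^0(Z_C,\omega)$ be its image under the Hodge--Tate map. Assume that $\theta\ne0$, and use the notation of Section \ref{bundles} over $C$.

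\subsection{Connections attached to torsion characters}

For $\tau:E_n\to C$, the character $\tau\chi_n$ of $\pi_1(Z_{\bar K})$ gives a line bundle with connection $(L_{n,\tau},\nabla_{n,\tau})$. The torsion bundle $L_{n,\tau}$ determines this character. Choose $s\in\Z_p^\times$ with $\tau(\zeta_n)=\zeta_n^{s}$, and put $\eps_{n,\tau}=p^n/s$. The following is a form of Coleman's description of the Hodge--Tate map \cite{Col84}, and it fixes the sign of $\theta$.

\begin{lemma}\label{bounded}
There is a quasi-compact open $\Omega\subset(\cJ^\circ)^{\mathrm{an}}$ such that, for all large $n$ and all $\tau$, some $b=b_{n,\tau}\in\Omega$ satisfies
$$
(L_{n,\tau},\nabla_{n,\tau})=(L_b,\ \nabla_b+\theta/\eps_{n,\tau}).
$$
\begin{proof}
Cover $J^{\mathrm{an}}$ by finitely many affinoids $W_i$, each having a lift to $\cJ^{\mathrm{an}}$ and a trivialisation of $\cP$ on $U_i\times W_i$ for some affinoid open $U_i\subset Z_C$. Suppose that $L_{n,\tau}\in W_i$. On $U_i$, the class $s\xi$ modulo $p^n$ is the Kummer class of a unit $h$ such that, in the chosen trivialisation and up to sign, $\nabla_{n,\tau}$ has connection form $p^{-n}d\log h$.

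The Hodge--Tate map is bounded on $\H^1(U_i,\Z_p(1))$, and sends the Kummer class of $h$ to $d\log h$ (\cite{Sch13b} Lemma 3.24). So $p^{-n}(d\log h-s\theta)$ is bounded on $U_i$, independently of $n$ and $\tau$. Hence $\nabla_{n,\tau}-\theta/\eps_{n,\tau}$ differs from the chosen connection by a bounded element of $\H^0(Z_C,\omega)$.

Finally, $L_{n,\tau}$ is a non-zero torsion point for large $n$, so it avoids a fixed open polydisc about the origin of $J$.
\end{proof}
\end{lemma}

Choose disjoint closed discs $\Delta_x$ about the zeros $x$ of $\theta$, with union $\Delta$. They are defined over a finite extension of $K$. We take them small enough for two conditions to hold. First, each $e_x$ extends to a horizontal basis of $L_b$ on $\Delta_x$, for all $b\in\Omega$. Second, differences of points of $\Delta_x$ lie in the formal group $\hat J$ of the N\'eron model of $J$.

\begin{lemma}\label{phase}
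For small $\eps_0>0$, there is an analytic map $(b,\eps)\mapsto P_\eps(b)$ from $\Omega\times\{|\eps|\le\eps_0\}$ to the Grassmannian of $\bH$, with $P_0=P$, having the following properties for $\eps\ne0$.
\begin{enumerate}
\item Restriction from $Z_C$ to $\Delta$ is an isomorphism on the de Rham cohomology of $(L_b,\nabla_b+\theta/\eps)$.
\item The $e_x$ identify $\H^1$ with $\H^1_{\dR}(\Delta,d+\theta/\eps)$, and this is isomorphic to $\bH$ by a map depending only on $\eps$. The image of $\H^0(Z_C,L_b\ten\omega)$ in $\bH$ is $P_\eps(b)$.
\end{enumerate}
\begin{proof}
Complete the $\Delta_x$ to a finite affinoid cover of $Z_C$ whose other members avoid the zeros of $\theta$. On these other members, and on all overlaps, $\theta^{-1}\nabla_b$ is bounded uniformly for $b\in\Omega$. Hence $\theta+\eps\nabla_b$ is bijective there for small $\eps$, and (1) follows from the \v Cech spectral sequence.

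Let $z$ be a coordinate on $\Delta_x$ centred at $x$, and $m$ the order of $\theta$ at $x$. Identify the summand $\bH_x$ of $\bH$ with the span of $dz,\dots,z^{m-1}dz$. The map
$$
\cO(\Delta_x)\oplus\bH_x\to\omega(\Delta_x),\qquad(h,\eta)\mapsto\theta h+\eps\,dh+\eta
$$
is an isomorphism of Banach spaces at $\eps=0$. It is therefore invertible for small $\eps$, with inverse analytic in $\eps$. The second component of the inverse gives the isomorphism in (2). Apply it to $\eta/e_x$, for $\eta\in\H^0(Z_C,L_b\ten\omega)$, to define $P_\eps(b)$. The resulting map to $\bH$ is injective because $\H^0(L_b)=0$, and at $\eps=0$ it is restriction to $\fd$.
\end{proof}
\end{lemma}

Given a linear map $\delta:U\to\Lie\cJ$, write $P_\eps(be^\delta)\subset\bH\ten C[[U^\vee]]$ for the pullback of $P_\eps$ along the formal family $v\mapsto b\exp\delta(v)$.

\begin{lemma}\label{limit}
Let $A\subset\cJ$ be the smallest algebraic subgroup whose Lie algebra contains $\delta(U)$. Let $\mathbf{P}$ be a projective scheme over $C$, and $\Sigma$ a Zariski closed subset of the product of $\mathbf{P}$ with the Grassmannian of $\bH$. Suppose that for infinitely many $n$ there are $\tau$ and $a_n\in\mathbf{P}(C)$ with
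$$
\big(a_n,\ P_{\eps_{n,\tau}}(b_{n,\tau}e^\delta)\big)\in\Sigma.
$$
Then there is a point $(a,b)$ of $\mathbf{P}\times\Omega$ over a complete algebraically closed extension of $C$, lying over a cluster point of the $(a_n,b_{n,\tau})$ in the Berkovich topology, such that
$$
(a,P(b'))\in\Sigma\qquad\text{for all } b'\in bA\cap\cJ^\circ.
$$
The same holds for two curves at once, with $\cJ=\cJ_X\times\cJ_Y$.
\begin{proof}
The hypothesis asserts the vanishing of certain power series in $v$. Their coefficients are obtained by applying invariant derivations of $\cJ$, so are locally analytic functions of $(a,b,\eps)$. The hypothesis thus defines a closed subset of the compact Berkovich space of $\mathbf{P}\times\Omega\times\{|\eps|\le\eps_0\}$. Our points have a cluster point in this subset, at which $\eps=0$. Over an algebraically closed complete extension of its residue field, we get $(a,P(be^\delta))\in\Sigma$. Now $P$ is algebraic, and $A$ is the Zariski closure of the formal group $\exp\delta(U)$.
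\end{proof}
\end{lemma}

\subsection{Comparison of Frobenius structures}

Let $B$ be the ring of functions on the Fargues--Fontaine space of $C^\flat$, so that $B[1/t]^{\phi=1}=B_e$ \cite{FF18}. Let $\bB$ be the corresponding pro-\'etale period sheaf. We use two comparison theorems.

The first is Scholze's (\cite{Sch13a} Theorems 5.1 and 8.4, and the proof of the latter). For a lisse $p$-adic sheaf $\mathbb{L}$ on $Z$, we have $\H^1(Z_C,\mathbb{L}\ten\bB)=\H^1(Z_C,\mathbb{L})\ten B$, and similarly for $\bB_{\dR}$. If $\mathbb{L}$ is de Rham, then $D_{\dR}\H^1(Z_C,\mathbb{L})=\H^1_{\dR}(Z,D_{\dR}\mathbb{L})$ as filtered spaces. This identification comes from the maps
\begin{equation}\label{poincare}
\H^1_{\dR}(U,D_{\dR}\mathbb{L})\ten B_{\dR}\to\H^1(U_C,\mathbb{L}\ten\bB_{\dR})
\end{equation}
given by the Poincar\'e lemma, which are natural in $\mathbb{L}$ and in the open subspace $U$.

The second is Bosco's (\cite{Bos23} Theorem 1.4, with $t$ inverted), together with the Hyodo--Kato isomorphism (\cite{CN25} \S4, \cite{Bos23} \S3). For a smooth quasi-compact separated rigid space $U$ over $K$, there are functorial equivalences
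\begin{align*}
\RG(U_C,\bB)[1/t]&\simeq(\RG_{\mathrm{HK}}(U_C)\ten B_{\log})^{N=0}[1/t],\\
\RG(U_C,\bB_{\dR})&\simeq\RG_{\dR}(U)\ten B_{\dR},\\
\RG_{\dR}(U_C)&\simeq\RG_{\mathrm{HK}}(U_C)\ten C,
\end{align*}
the tensor products being solid. We need only the following consequence.

\begin{lemma}\label{restrict}
For large $n$, restriction from $Z_C$ to $\Delta_C$ is an isomorphism on the cohomology of $E_n(\chi_n)\ten\bB[1/t]$ and of $E_n(\chi_n)\ten\bB_{\dR}$.
\begin{proof}
These groups are the direct summands, for the primitive characters, of the cohomology of the $\Z/p^n$-covers of $Z$ and $\Delta$. By Lemmas \ref{bounded} and \ref{phase}, restriction is a quasi-isomorphism on this summand of the de Rham complex. It is strict, by the open mapping theorem. The coefficient field of Hyodo--Kato cohomology is a topological direct summand of $C$, so the third equivalence above gives a quasi-isomorphism on the same summand of $\RG_{\mathrm{HK}}$. Now apply the first two equivalences.
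\end{proof}
\end{lemma}

\begin{lemma}\label{trivial}
Over a finite extension of $K$, the pushout of $\cT$ along $V\to V\ten\bB[1/t]^{\phi=1}$ has a section on each $\Delta_x$.
\begin{proof}
Take an algebraic point $x'\in\Delta_x$. The fibre $\cT_{x'}$ has class in $\H^1_e$, so it is enough to trivialise the difference $\cT-\cT_{x'}$. This is a pushout of the pullback, along $z\mapsto[z-x']$, of the $T_p\hat J$-torsor $\varprojlim_p\hat J\to\hat J$.

Since $J$ is semistable, $\hat J$ is $p$-divisible. Cartier duality \cite{Tat67} and the map $\log[\,\cdot\,]:\varprojlim_p\hat{\mathbb{G}}_m\to\bB^{\phi=p}$ give a Galois equivariant homomorphism
$$
w:\varprojlim_p\hat J\to T_p\hat J\ten t^{-1}\bB^{\phi=p},
$$
which is the natural inclusion on $T_p\hat J$. For a local section $y$ of the torsor, $y-w(y)$ is independent of $y$, and is the required section.
\end{proof}
\end{lemma}

Put $\bV=D(V)$ and $\bS=D(S)=C[[\bV]]$. Regard $\cT$ as an extension of $\Q_p$ by $V$. It is de Rham at a point, hence de Rham (\cite{LZ17} Theorem 1.3). Its realisation $\cT_{\dR}$ is a $\bV\ten\cO$-torsor with connection. The sections of Lemma \ref{trivial}, pushed into $\bB_{\dR}$, give horizontal sections $t_x$ of $\cT_{\dR}$ on the $\Delta_x$. Choose also a point of $\cT_{\dR}$ over the base point.

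Now $\Lie\cJ$ classifies $\cO$-torsors with connection, with chosen points over the base point and the zeros of $\theta$. Pushing out $(\cT_{\dR},t_x)$ along linear forms therefore defines a linear map
$$
\delta:\bV^\vee\to\Lie\cJ,
$$
independent of $n$. Up to sign, its projection to $\Lie J=\H^1(Z_C,\cO)$ is induced on $\Gr^0_{\Fil}$ by the injection $V^\vee\to\H^1(Z_{\bar K},\Q_p)$. This projection has rank $g_Y$.

\begin{theorem}\label{period}
For large $n$, the truncations of $\hat\cH_Z$ are semistable, and the following hold for every $\tau$.
\begin{enumerate}
\item There is an $\bS$-linear isomorphism $D_\tau(\hat\cH_Z)\cong D_\tau(M_Z)\ten\bS$, commuting with $\Phi$ and $N$, and equal to the identity on the fibre.
\item Identify $D_\tau(M_Z)$ with $\bH$ by Lemma \ref{phase}. Then $\Fil^2D_\tau(\hat\cH_Z)=0$, and the $\bS$-submodule generated by $\Fil^1D_\tau(\hat\cH_Z)$ is $P_{\eps_{n,\tau}}(b_{n,\tau}e^\delta)$.
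\item If $\theta$ has simple zeros, then $D(M_Z)$ has $N=0$, slope $\frac12$ and weight $1$.
\end{enumerate}
\begin{proof}
Write $\chi$ for the local system $E_n(\chi_n)$, and $S_k(\cT)$ for the twist of $S_k$ by $\cT$. The $k$th truncation of $\hat\cH_Z$ is $\H^1(Z_C,\chi\ten S_k(\cT))$. Exponentiating the sections of Lemma \ref{trivial} makes $S_k(\cT)\ten\bB[1/t]$ constant on $\Delta$. With Lemma \ref{restrict}, this gives maps
\begin{align*}
\H^1(Z_C,\chi\ten S_k(\cT))&\to\H^1(\Delta_C,\chi\ten S_k(\cT)\ten\bB[1/t])\\
&\cong\H^1(\Delta_C,\chi\ten\bB[1/t])\ten S_k\ \cong\ M_Z\ten S_k\ten B[1/t].
\end{align*}
They commute with $\phi$, with the Galois action and with $E_n\ten S_k$. The composite thus lands in $M_Z\ten S_k\ten B_e$, and is the natural inclusion for $k=1$. By Nakayama's lemma it extends to an isomorphism
$$
\Psi:\H^1(Z_C,\chi\ten S_k(\cT))\ten B_e\cong M_Z\ten S_k\ten B_e.
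$$
Tensoring with $B_{\st}$ and taking invariants proves semistability and (1).

For (2), the $\tau$-component of the de Rham realisation of $\chi\ten S(\cT)$ is the line bundle over $Z_C\times\mathrm{Spf}\,\bS$ underlying $b_{n,\tau}e^\delta$, with $\theta/\eps_{n,\tau}$ added to its connection. Consider the map on its de Rham cohomology given by restricting to $\Delta$ and trivialising by the $t_x$. By naturality of (\ref{poincare}), this agrees with $\Psi\ten B_{\dR}$ after mapping to $\H^1(\Delta_C,\chi\ten\bB_{\dR})\ten S_k$. By Lemma \ref{restrict}, the two maps are equal. So the isomorphism (1) is the identification of Lemma \ref{phase} for the family $b_{n,\tau}e^\delta$.

Since $\Fil^1\bV=0$, the coefficient bundle has $\Fil^1=0$. On cohomology, therefore, $\Fil^2=0$, and $\Fil^1$ consists of classes of global holomorphic forms. Thus $\Fil^1$ lies in $P_{\eps_{n,\tau}}(b_{n,\tau}e^\delta)$. It surjects onto $\Fil^1D_\tau(M_Z)$, which is the fibre of this submodule, so generates it.

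For (3), Lemma \ref{restrict} decomposes $M_Z\ten B[1/t]$ into summands indexed by the discs, compatibly with $\phi$ and the Galois action. So $D_{\st}(M_Z)=\bigoplus_xD_x$ as a $(\phi,N)$-module, where $D_x$ consists of the classes vanishing on the other discs. Let $K_0$ be the maximal unramified subfield of $K$. Each $D_x$ is one-dimensional over the field $E_n\ten K_0$, so is isoclinic with $N=0$.

By the \v Cech argument of Lemma \ref{phase}, a class in $D_x$ vanishes on the union of all members of the cover other than $\Delta_x$. For $x\ne x'$ these two unions cover $Z$. Hence $D_x$ and $D_{x'}$ are orthogonal for Poincar\'e duality on the cyclic cover, which is perfect on $M_Z$. Each $D_x$ is then self-dual up to a Tate twist, so has slope $\frac12$. As $M_Z$ is pure of weight $1$ and $N=0$, all its weights are $1$.
\end{proof}
\end{theorem}

\begin{remark}
Lemma \ref{phase} is a stationary phase principle, in the spirit of \cite{Lau87}. The role of zeros of differentials in the stable reduction of $p^n$-covers appears in the work of Coleman and McCallum \cite{CM88} and of Lepage \cite{Lep13}. Playing Frobenius against a varying Hodge filtration, as we do next, is also the idea behind \cite{LV20}.
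\end{remark}

\subsection{Constant submodules}

\begin{lemma}\label{constant}
Let $U$ be a pure $(\Phi,N)$-module of weight $w$, and $\cR\subset U\ten\bS$ an $\bS$-module direct summand stable under $\Phi$ and $N$. If its fibre $\cR_0\subset U$ has $N=0$ and all weights equal to $w$, then $\cR=\cR_0\ten\bS$.
\begin{proof}
If $\cR\subset\cR_0\ten\bS$ modulo terms of degree $\ge k$, where $k\ge1$, the terms of degree $k$ give a $(\Phi,N)$-linear map
$$
\cR_0\to(U/\cR_0)\ten\Sym^k\bV.
$$
The target is pure of weight $w-k$, so the kernel of $N$ on it has no part of weight $w$. The map is thus zero. Conclude by induction and Nakayama's lemma.
\end{proof}
\end{lemma}

If $J_Y$ has good reduction, put $V^0=V$. Otherwise $V$ has a $G$-stable filtration whose graded pieces have weights $-2,-1,0$, the outer ones being $\Q_p(1)^r$ and $\Q_p^r$ with $r>0$. In this case let $V^0$ be the quotient $\Q_p^r$. Let $S^0$ be the completed symmetric algebra of $V^0$, and $\delta^0$ the restriction of $\delta$ to $D(V^0)^\vee$. In both cases $\Gr^0_{\Fil}D(V^0)^\vee\ne0$, so $\delta^0$ has non-zero projection to $\Lie J$.

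\begin{lemma}\label{fixed}
Let $\hat\cE$ be a finite free $E_n\ten S$-module with a compatible $G$-action which is trivial on $G_\infty$, and with semistable truncations. Let $R$ be its fibre. Suppose that $D(R)$ has $N=0$ and weight $0$, and that $D(\hat\cE)=D(R)\ten\bS$ compatibly with $\Phi$ and $N$. Then the constant section
$$
D(R)\to D(\hat\cE\ten_SS^0)
$$
preserves the Hodge filtration.
\begin{proof}
Fix a truncation $\cE_k$. Let $\mathbb{G}$ be the Tannakian group of the $\Q_p$-representation $V\oplus\cE_k$ for the fibre functor $D$, and $\g$ its Lie algebra. Over $C$, this group is isomorphic to the Zariski closure of the image of $G$. Enlarging $K$, we may assume it to be connected.

By Sen's theorem \cite{Sen73}, the image of inertia in a Hodge--Tate representation is open in its Zariski closure. Here that image embeds in $\GL(V)$, since $G_\infty$ acts trivially, and the quotient of $G$ by inertia is abelian. So $[\g,\g]$ acts faithfully on $\bV$.

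The weights define a cocharacter of $\mathbb{G}$, and hence a grading $\g=\bigoplus\g_i$. We have $\g_i\subset[\g,\g]$ for $i\ne0$, and $N\in\g_{-2}$. If $J_Y$ has good reduction, $\bV$ has a single weight, so $\g=\g_0$. This preserves the weight zero part $D(R)\ten1$ of $D(\cE_k)$.

Otherwise, $\g$ preserves the weight filtration of $\bV$, so $\g_i=0$ for $i>0$. An element $y\in\g_0$ acts by zero on the weight $0$ part of $\bV$, and by a scalar on the weight $-2$ part. So $[y,N]$ is a multiple of $N$ on $\bV$, and hence in $\g$. Therefore $\g_0$ preserves the kernel of $N$ on the weight zero part of $D(\cE_k)$. By purity of the $\Sym^j\bV$, this kernel is $D(R)\ten1$. The $\g_i$ with $i<0$ act by zero on $D(\cE_k\ten_SS^0)$, which has weight zero.

In both cases, the image of the constant section in $D(\cE_k\ten_SS^0)$ is $\g$-stable, so the section is $\mathbb{G}$-equivariant. It is then a $C$-linear combination of maps of Galois representations, and these preserve $\Fil$.
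\end{proof}
\end{lemma}

\section{Consequences for fundamental groups}\label{cons}

We keep the setting of Section \ref{alex}, and first explain how $\xi$ is chosen. Each argument below involves finitely many finitely generated $\Lambda$-modules and maps between them. Take a non-zero $\lambda\in\Lambda$ whose inversion makes all these modules, and all the cokernels, free. We require that
\begin{enumerate}
\item[(a)] $\lambda\notin\fm_n$ for all large $n$;
\item[(b)] $\theta_Y$ is general, and $\theta_X\ne0$;
\item[(c)] $\xi\circ(\alpha^{\ab}-f_*)\ne0$ for each dominant $f:X_{\bar K}\to Y_{\bar K}$ with $f_*\ne\alpha^{\ab}$.
\end{enumerate}
By Weierstrass preparation, (a) holds if the lowest homogeneous term of $\lambda$ in $S$ does not vanish at $\xi$. The map $\xi\mapsto\theta_Z$ extends linearly to $V^\vee\ten C$, and has rank $g_Y$ by the Hodge--Tate decomposition. So the three conditions exclude only countably many proper algebraic cones in $V^\vee\ten C$. By Baire's theorem, a suitable $\xi$ exists.

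\subsection{Irreducibility}

\begin{theorem}\label{irred}
The group $G_\infty$ acts absolutely irreducibly on $\cH_Y\ten_\Lambda\mathrm{Frac}\,\Lambda$.
\begin{proof}
We omit the subscript $Y$, take $n$ large, and abbreviate $P_{\eps_{n,\tau}}(b_{n,\tau}e^\delta)$ to $P_{n,\tau}$. The group $A$ which Lemma \ref{limit} attaches to $\delta$ surjects onto $J$.

First, suppose that $\cH'\subset\cH$ is a $G$-stable submodule of rank $r$, with $0<r<2g-2$. Let $M'\subset M$ be its fibre at $\fm_n$. By Theorem \ref{period}(3) and Lemma \ref{constant}, $D_\tau(\hat\cH')=D_\tau(M')\ten\bS$. Since $D(M')$ has slope $\frac12$, there is some $\tau$ with $\dim\Fil^1D_\tau(M')\ge r/2$. Lifting a basis of this space to $\Fil^1D_\tau(\hat\cH')$ shows that $D_\tau(M')\ten\bS$ meets $P_{n,\tau}$ in rank at least $r/2$. Lemma \ref{limit} now gives an $r$-dimensional subspace of $\bH$ contradicting Lemma \ref{stable}(2).

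The socle of $\cH\ten\mathrm{Frac}\,\Lambda$ for the normal subgroup $G_\infty$ is $G$-stable, so it is everything. The representation is thus semisimple, and it remains to show that
$$
\cE=\End_\Lambda(\cH)^{G_\infty}
$$
has rank one. Let $R\subset\End_{E_n}(M)$ be its fibre. Then $D(R)$ has $N=0$, slope $0$ and weight $0$, so Lemma \ref{constant} gives $D_\tau(\hat\cE)=D_\tau(R)\ten\bS$.

We claim that $\Fil^1D(R)=0$ for large $n$. If not, then for infinitely many $n$ there is a non-zero $a_n\in\Fil^1D_\tau(R)\subset\End(\bH)$, for some $\tau$. By Lemma \ref{fixed}, the constant endomorphism $a_n$ of $D_\tau(\hat\cH\ten_SS^0)$ maps $\Fil^1$ into $\Fil^2=0$. So it kills $P_{\eps_{n,\tau}}(b_{n,\tau}e^{\delta^0})$. Applying Lemma \ref{limit} to $\delta^0$ and the projective space of $\End(\bH)$ contradicts Lemma \ref{stable}(1).

The Hodge weights of $R$ are therefore $\le0$. They sum to zero, so all vanish. It follows that $D_\tau(\hat\cE)$ is generated by $\Fil^0$, and so preserves $P_{n,\tau}$.

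If $\cE$ has rank greater than one, each $D_\tau(R)$ contains a non-zero element of trace zero. Lemma \ref{limit} then gives $b$ and a non-scalar $a\in\End(\bH)$ preserving $P(b')$ for all $b'\in bA\cap\cJ^\circ$. Subtract an eigenvalue, so that $\ker a$ and $\mathrm{Im}\,a$ are proper non-zero subspaces. For generic $b'$, Lemma \ref{stable}(2) gives
$$
g-1\le\dim(\ker a\cap P(b'))+\dim(\mathrm{Im}\,a\cap P(b'))<\tfrac12\dim\bH=g-1,
$$
which is absurd.
\end{proof}
\end{theorem}

\subsection{Local fields}

\begin{lemma}\label{exist}
There is a dominant morphism $f:X_{\bar K}\to Y_{\bar K}$ with $f_*=\alpha^{\ab}$.
\begin{proof}
Let $\cE=\Hom_\Lambda(\cH_Y,\cH_X)^{G_\infty}$, which has positive rank by Lemma \ref{spread}. By Theorem \ref{irred}, the evaluation map $\cE\ten\cH_Y\to\cH_X$ is generically injective. For large $n$, the fibre $R$ of $\cE$ at $\fm_n$ is thus non-zero, and
$$
R\ten_{E_n}M_Y\hookrightarrow M_X.
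$$

For each $\tau$, both Hodge weights $0$ and $1$ occur in $D_\tau(M_Y)$, and no others occur in $D_\tau(M_X)$. So all Hodge weights of $R$ are zero. By weak admissibility, $D(R)$ has slope $0$ and $N=0$. By Theorem \ref{period}(3), $D(R\ten_{E_n}M_Y)$ then has slope $\frac12$, so it lies in the weight $1$ part of $D(M_X)$. Hence $D(R)$ has weight $0$.

Lemma \ref{constant} now applies inside the pure module $\Hom(D_\tau(M_Y),D_\tau(M_X))$, and gives $D_\tau(\hat\cE)=D_\tau(R)\ten\bS$. This module is generated by $\Fil^0$. So by Theorem \ref{period}(2), any non-zero $a_n\in D_\tau(R)$ is a constant map $\bH_Y\to\bH_X$ with
$$
a_n\,P_{\eps_{n,\tau}}(b^Y_{n,\tau}e^{\delta_Y})\subset P_{\eps_{n,\tau}}(b^X_{n,\tau}e^{\delta_X}).
$$

Apply Lemma \ref{limit} with $\delta=(\delta_X,\delta_Y)$. Both projections of $\delta$ to the Jacobians have rank $g_Y\ge2$, so the resulting $A$, $a$ and $b$ satisfy the hypotheses of Theorem \ref{fourier}. We obtain a dominant $f$ with $f^*L_{b_Y}\cong L_{b_X}$. By rigidity, $f$ is defined over $\bar K$.

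The map $(b_X,b_Y)\mapsto L_{b_X}\ten f^*L_{b_Y}^{-1}$ sends our cluster point to the origin of $J_X$. A small open polydisc about the origin contains no other torsion point. So for infinitely many $n$ we have $L^X_{n,\tau}\cong f^*L^Y_{n,\tau}$ for some $\tau$. This says that $\xi\circ\alpha^{\ab}\equiv\xi\circ f_*$ modulo $p^n$ on $\pi_1(X_{\bar K})$. Hence $\xi\circ(\alpha^{\ab}-f_*)=0$, and condition (c) gives $f_*=\alpha^{\ab}$.
\end{proof}
\end{lemma}

\begin{theorem}\label{main}
Let $K$ be a finite extension of $\Q_p$. Let $X$ be a smooth projective geometrically connected variety over $K$, and $Y$ a smooth projective geometrically connected curve over $K$ of genus at least two. Then $f\mapsto f_*$ is a bijection from the dominant $K$-morphisms $X\to Y$ to each of the following sets:
\begin{enumerate}
\item the equivariant surjections $\cL(X)\to\cL(Y)$, modulo inner automorphisms;
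\item the equivariant surjections $\cL^{\met}(X)\to\cL^{\met}(Y)$, modulo inner automorphisms.
\end{enumerate}
\begin{proof}
A dominant morphism is surjective on $V$, hence on the Lie algebras, and is determined by its effect on $V$. So both maps are well defined and injective.

Let $\alpha$ be an equivariant surjection of either kind. It suffices to find a dominant $f$ over $\bar K$ with $f_*=\alpha^{\ab}$. Indeed, $\alpha^{\ab}$ commutes with $G$ and determines $f$, so $f$ descends to $K$, and Lemma \ref{unique} shows that it induces $\alpha$. If $\dim X=1$, then $X$ has genus at least two, and Lemma \ref{exist} provides $f$.

In higher dimensions, every finite subset of $X(\bar K)$ lies on a smooth complete intersection curve $X_1$ of large degree. By the Lefschetz theorem, $\pi_1(X_{1,\bar K})\to\pi_1(X_{\bar K})$ is onto, so $J_{X_1}\to\mathrm{Alb}\,X$ has connected kernel. Lemma \ref{exist} gives a morphism $X_1\to Y$ whose effect on Tate modules factors through $\alpha^{\ab}$. The induced map $J_{X_1}\to J_Y$ therefore factors through a homomorphism $h:\mathrm{Alb}\,X\to J_Y$ inducing $\alpha^{\ab}$. In particular $h$ is independent of $X_1$.

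The composite $X\to\mathrm{Alb}\,X\to J_Y$ thus maps each finite subset of $X$ into a translate of $Y$. The translates containing the image of a given point form a closed subset of $J_Y$. As $J_Y$ is Noetherian, one translate contains the image of $X$. This gives $f$.
\end{proof}
\end{theorem}

\begin{corollary}\label{isom}
Two curves over $K$ are isomorphic if and only if their Lie algebras $\cL$, or $\cL^{\met}$, are equivariantly isomorphic. The group of equivariant outer automorphisms of either Lie algebra of a curve $Y$ is $\mathrm{Aut}_K(Y)$.
\begin{proof}
Apply Theorem \ref{main} to an isomorphism and its inverse.
\end{proof}
\end{corollary}

\begin{corollary}
For a pointed curve $Y$ over $K$, the Lie algebra $\cL(Y)$ has no weight decomposition which is compatible with the bracket and invariant under an open subgroup of $G$.
\begin{proof}
Such a decomposition would give, over a finite extension of $K$, equivariant automorphisms acting on $V_Y$ by every scalar in $\Q_p^\times$. But $Y$ has only finitely many automorphisms.
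\end{proof}
\end{corollary}

For good reduction, $\cL(Y)$ is crystalline, and $D_{\cris}\cL(Y)$ is the Lie algebra of the crystalline fundamental group, with the Hodge filtration of the de Rham fundamental group (\cite{Pri04} Corollaries 3.3 and 3.4, \cite{Ols11}). Since $D_{\cris}$ is a fully faithful tensor functor, Corollary \ref{isom} gives a Torelli theorem.

\begin{corollary}
Let $X$ and $Y$ be pointed curves over $K$ with good reduction. If the Lie algebras of their crystalline fundamental groups are isomorphic, compatibly with Frobenius and the Hodge filtration, then $X\cong Y$ as unpointed curves.
\end{corollary}

\begin{remark}
We have not treated affine curves. For once-punctured elliptic curves, even the profinite metabelian fundamental group can fail to determine the curve (\cite{Yam26} Remark 4.3).
\end{remark}

\subsection{Global fields}

Over a number field, Galois equivariance at a single prime already forces a map to be geometric.

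\begin{corollary}
Let $X$ be a variety and $Y$ a curve over a number field $F$, and let $\fp$ be a prime of $\bar F$ above $p$. Suppose that a surjection $\alpha:\cL(X)\to\cL(Y)$ is equivariant for an open subgroup of the decomposition group $G_\fp$. Then $\alpha$ is induced by a unique dominant morphism $f:X_{\bar F}\to Y_{\bar F}$. In particular, $\alpha$ is equivariant for an open subgroup of $\Gal(\bar F/F)$. It is equivariant for the whole group if and only if $f$ is defined over $F$. The same holds for $\cL^{\met}$.
\begin{proof}
Extending an algebraically closed ground field of characteristic zero changes neither the geometric fundamental groups nor the set of dominant morphisms to $Y$. So Theorem \ref{main}, applied over a finite extension of the completion of $F$ at $\fp$, gives $f$ over $\bar F$. It is defined over a finite extension of $F$, and the last assertion follows from its uniqueness.
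\end{proof}
\end{corollary}

\end{document}
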